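\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Api}{\mathbb A^\pi}
\newcommand{\Q}{\mathrm Q}
\newcommand{\U}{\mathfrak U}
\newcommand{\R}{\mathcal R}
\newcommand{\tR}{\widetilde{\mathcal R}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\s}{\mathsf s}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Proj}{Proj}
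\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Quiver Hecke superalgebras and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{categorification, quiver Hecke superalgebras, mapping class groups}

\begin{abstract}
To a Cartan superdatum and a compact oriented surface with marked boundary we attach a triangulated supercategory built from quiver Hecke superalgebras. We prove that these supercategories satisfy a gluing law and carry faithful, homotopy coherent actions of the mapping class groups. Their Grothendieck groups are the mapping class group representations defined by the Borel part of the quantum Kac-Moody (super)algebra, in every genus and for generic $q$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Our starting point is a supercategorification theorem of Kang, Kashiwara and Oh. Fix a Cartan superdatum with index set $I$, root lattice $\Q$ and parity function $p$. For $\beta\in\Q^+$, let $R(\beta)$ be the quiver Hecke superalgebra of Kang, Kashiwara and Tsuchioka \cite{KKT11}. When no index is odd, it is the algebra of Khovanov-Lauda and Rouquier \cite{KL09,R08}. Put $\Api=\Z[q^{\pm1},\pi]/(\pi^2-1)$. It is shown in \cite{KKO13}, extending \cite{HW12}, that
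\[
U^-_{\Api}(\mathfrak g)\simeq\bigoplus_{\beta\in\Q^+}[\Proj R(\beta)],
\]
where $\Proj$ denotes finitely generated projective graded supermodules. The left side is half of a quantum Kac-Moody algebra at $\pi=1$, and half of a quantum Kac-Moody superalgebra at $\pi=-1$.

Theorems of this kind go back to a proposal of Crane and Frenkel \cite{CF94}, whose aim was to lift to categories the topological field theories that come from quantum groups. In dimension two this asks for a category attached to each surface, with an action of the mapping class group. In this paper we construct such categories for surfaces with boundary, for every Cartan superdatum.

Let us describe the representations to be lifted. Adjoining idempotents gives the quantum Borel algebra $H=\bigoplus_{\lambda\in\Q}U^-_{\Api}(\mathfrak g)1_\lambda$. It is a Hopf algebra in the usual completed sense, with
\[
\Delta(f_i)=f_i\otimes1+k_i\otimes f_i,\qquad
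k_i=\sum_\lambda q^{(\alpha_i|\lambda)}\pi^{p(i)p(\lambda)}1_\lambda .
\]
A surface of genus $g$ with one boundary circle is cut into a disc by $2g$ arcs. Put a copy of $H$ on each arc. Sliding one arc along another acts, up to normalization, by
$x\otimes y\mapsto\sum x_{(1)}\otimes x_{(2)}y$,
and these moves give an action of the mapping class group on $H^{\otimes2g}$. See \cite{MV21} for such actions in general. Closely related representations for $\mathfrak{sl}_2$, and their connection with quantum representations at roots of unity, are studied in \cite{BPS21,DM22}.

Categorical actions of braid groups have been constructed from quiver Hecke algebras by Webster \cite{W17}; see \cite{ADLSZ24} for a Floer theoretic description of these algebras. For surfaces of arbitrary genus, the closest earlier work is of two kinds. The topological Fukaya category of a surface \cite{DK18,HKK17} is glued from triangles and has a coherent mapping class group action. It corresponds to a single strand in our setting. Bordered Heegaard Floer theory allows many strands and gives faithful actions \cite{LOT13,LOT15}. Manion and Rouquier \cite{MR20} showed that it is governed by the categorified positive half of $\mathfrak{gl}(1|1)$, and proposed this as a model for a theory attached to simple Lie algebras. We know of no such theory in positive genus, even for $\mathfrak{sl}_2$.

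Let $\Sigma$ be a compact oriented surface with a finite set $M$ of marked points on the boundary, as in Section \ref{sec:surf}. We construct a triangulated supercategory $\F(\Sigma)$ with the following properties (Theorems \ref{th:main}, \ref{th:K} and \ref{th:faithful}).
\begin{enumerate}[(a)]
\item The mapping class group of $\Sigma$ acts on $\F(\Sigma)$, and the action is homotopy coherent.
\item Each boundary segment gives an action of the quiver Hecke superalgebras which commutes with the mapping class group. Gluing two segments corresponds to a relative tensor product.
\item If $\Sigma$ is connected and $r=\operatorname{rank}H_1(\Sigma,M)$, then $\F(\Sigma)$ has a semiorthogonal decomposition into categories of perfect complexes over the superalgebras $R(\beta_1)\otimes\cdots\otimes R(\beta_r)$. Its Grothendieck group is $H^{\otimes r}$, with the action defined by the Hopf algebra $H$.
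\item The action on $\F(\Sigma)$ is faithful.
\end{enumerate}

The proof has three steps. First we lift the iterated coproducts of $H$ to bimodule categories $\B_n$. This amounts to a tensor product of 2-representations of the negative half. The idea of such a product is due to Rouquier, whose construction is announced in \cite[\S1.1]{MR20}; see also \cite{McM24,MT26}. We build the version we need from scratch, signs included. We use a one-sided form of Webster's red strands, and a cokernel construction akin to Vera's adjoint action \cite{Ve20}.

Secondly we prove that $\B_n$ is rigid: its space of pointed autoequivalences is contractible. Thirdly we lift the antipode and show that its square is inner. This turns $\B_n$ into a category attached to an $(n+1)$-gon with no preferred side. We then glue polygons, following the scheme of \cite{Co04,DK18,MW24}. Rigidity supplies all the coherence data, so no relation of the mapping class group has to be checked by hand.

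We do not treat closed surfaces, roots of unity, or manifolds of dimension three and four.

\section{Preliminaries}

\subsection{Quiver Hecke superalgebras}
Let $\Bbbk$ be a field of characteristic $\ne2$. A Cartan superdatum consists of a symmetrizable Cartan datum with matrix $(a_{ij})_{i,j\in I}$ and a function $p\colon I\to\Z_2$ such that $a_{ij}$ is even whenever $p(i)=1$. We take $I$ finite and nonempty, and extend $p$ additively to $\Q=\bigoplus\Z\alpha_i$.

Fix parameters $\mathcal Q_{ij}$ over $\Bbbk$ as in \cite[\S8.1]{KKO13}. The superalgebras $R(\beta)$ form a graded strict monoidal supercategory $\R$. Its objects are the words $X=F_{i_1}\cdots F_{i_n}$, and we put $|X|=n$ and $\wt X=\sum\alpha_{i_k}$. Its morphisms are generated by the dots $x\colon F_i\to F_i$, of degree $(\alpha_i|\alpha_i)$ and parity $p(i)$, and the crossings $\tau\colon F_iF_j\to F_jF_i$, of degree $-(\alpha_i|\alpha_j)$ and parity $p(i)p(j)$. Morphisms on disjoint sets of letters supercommute. With $\epsilon=(-1)^{p(i)p(j)}$, the relations on $F_iF_j$ are
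\begin{equation}\label{eq:R1}
\tau x_2=\epsilon x_1\tau+\delta_{ij},\qquad
x_2\tau=\epsilon\tau x_1+\delta_{ij},\qquad
\tau^2=\mathcal Q_{ij}(x_1,x_2).
\end{equation}
Here $\mathcal Q_{ij}\ne0$ for $i\ne j$. About the relation on $F_iF_jF_k$ we only need to know that
\begin{equation}\label{eq:R2}
\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1\ \text{ is a polynomial in the dots, zero unless }i=k.
\end{equation}

We use the following results. The products of a monomial in the dots with one reduced diagram for each permutation form a basis of $R(\beta)$ \cite[Corollary 3.15]{KKT11}. Every simple graded supermodule $L$ has endomorphism ring $\Bbbk$ and satisfies $L\not\simeq\Pi L$ \cite[Lemma 8.4, Theorem 8.6]{KKO13}. Hence, by \cite[Corollary 8.15]{KKO13},
\begin{equation}\label{eq:K0}
\bigoplus_{\beta_1,\dots,\beta_r}[\Proj(R(\beta_1)\otimes\cdots\otimes R(\beta_r))]
\simeq U^-_{\Api}(\mathfrak g)^{\otimes r}.
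\end{equation}

\subsection{Module categories}
Let $\V$ be the symmetric monoidal category of finite-dimensional $\Z\times\Z_2$-graded vector spaces, with signs governed by $\Z_2$. All exact and stable categories below are idempotent complete and carry an action of $\V$, and all functors are $\V$-linear. A morphism $N\to N'$ of degree $a$ and parity $b$ is the same as a morphism $q^a\Pi^bN\to N'$.

A \emph{stable category} means a small stable $\infty$-category of this kind. One may equally use graded dg supercategories up to Morita equivalence. Stable categories admit colimits, and a tensor product which preserves them and has unit $D^b(\V)$ \cite{BGT13,Lur17}. A \emph{shift} is a functor $q^a\Pi^b[c]$. We write $\HOM$ for morphisms of all degrees, parities and cohomological degrees.

We use the universal property of the bounded derived category of an exact category $\N$ \cite[\S7.4]{BCKW19}. The embedding $\N\to D^b(\N)$ is fully faithful, is closed under extensions and reflects exactness. Exact functors from $D^b(\N)$ to a stable category are the same as additive functors on $\N$ which send conflations to cofiber sequences. Applying this in each variable, exact actions on $\N$ and exact equivariant functors extend uniquely to $D^b(\N)$.

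For $\lambda,\lambda'\in\Q$, let $\U(\lambda,\lambda')$ be the stable category generated by the words of weight $\lambda'-\lambda$. Thus $\U(\lambda,\lambda')\simeq K^b(\Proj R(\lambda'-\lambda))$, and it is zero unless $\lambda'-\lambda\in\Q^+$. We write its words as $1_\lambda X1_{\lambda'}$. Concatenation makes $\U$ a category enriched in stable categories, with set of objects $\Q$. Its Grothendieck ring is $H$.

A left $\U$-module $\C$ has components $\C_\lambda$ and functors $F_i\colon\C_\lambda\to\C_{\lambda-\alpha_i}$. A right module $\M$ has components $\M^\lambda$ and functors $\M^\lambda\to\M^{\lambda+\alpha_i}$. We call the indices \emph{labels}. The \emph{contraction} $\M\otimes_\U\C$ is the colimit of the bar construction, whose terms are
\[
\bigoplus\M^{\lambda_0}\otimes\U(\lambda_0,\lambda_1)\otimes\cdots\otimes\U(\lambda_{m-1},\lambda_m)\otimes\C_{\lambda_m}.
\]
A module may carry several commuting actions, each with its own label. We write $W^{(k)}$ for a word acting through the $k$-th right action. An \emph{exact module} is a family of exact categories on which $\R$ acts in the same way by exact functors.

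A \emph{semiorthogonal decomposition} is a totally ordered generating family of thick subcategories $\M_s$ with $\HOM(\M_s,\M_t)=0$ for $s>t$.

\begin{lemma}\label{lem:sod}
Suppose that a right module $\M$ has a semiorthogonal decomposition into submodules $\M_s$. Then, for every left module $\C$, the functors $\M_s\otimes_\U\C\to\M\otimes_\U\C$ are fully faithful and give a semiorthogonal decomposition.
\end{lemma}

\begin{proof}
Suppose there are two pieces. The action preserves both, so the two projections are equivariant. They are adjoint to the inclusions, and form a cofiber sequence with the identity functor. Contraction preserves equivariant adjunctions and cofiber sequences of equivariant functors, which gives the assertion. The finite case follows by induction, and the general case by a filtered colimit.
\end{proof}

\section{Red objects}

In this section, we study objects which the letters $F_i$ can cross in one direction. All the sign computations of the paper are made here.

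\subsection{The functors $\Phi_j$}
Let $\N=(\N^\nu_\lambda)$ be an exact bimodule.

\begin{definition}
A \emph{red object} of weight $\mu\in\Q$ is a family $J=(J_\nu\in\N_{\mu+\nu}^\nu)$ with morphisms $\psi_i\colon J_{\nu-\alpha_i}F_i\to F_iJ_\nu$, of degree $(\alpha_i|\mu)$ and parity $p(i)p(\mu)$, such that
\begin{equation}\label{eq:red}
\psi_i\circ Jx=(-1)^{p(i)p(\mu)}xJ\circ\psi_i,\qquad
\psi^{[2]}\circ J\tau=\tau J\circ\psi^{[2]}.
\end{equation}
Here $\psi^{[2]}=F_i\psi_k\circ\psi_iF_k$, and we omit $\nu$ from now on. A homogeneous morphism of red objects is a morphism which supercommutes with the $\psi_i$.
\end{definition}

If $\psi_j$ is an inflation, we write $\Phi_jJ$ for its cokernel.

\begin{lemma}\label{lem:Phi}
The morphisms $\psi_i'=\tau J\circ F_j\psi_i\colon F_jJF_i\to F_iF_jJ$ make $\Phi_jJ$ a red object of weight $\mu-\alpha_j$. The dot and the crossing induce morphisms of red objects $\Phi_jJ\to\Phi_jJ$ and $\Phi_j\Phi_kJ\to\Phi_k\Phi_jJ$, whenever these objects are defined.
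\end{lemma}

\begin{proof}
In exponents we write $i,j,k,\mu$ for their parities. By \eqref{eq:red}, we have $\psi'_i\circ\psi_jF_i=\psi^{[2]}\circ J\tau$, which factors through $F_i\psi_j$. So $\psi_i'$ descends to the cokernels, and so does $xJ$. The object $\Phi_j\Phi_kJ$ is the quotient of $F_jF_kJ$ by the images of $F_j\psi_k$ and $\tau\circ F_k\psi_j$. Since $\tau^2$ is a polynomial in the dots, $\tau J$ descends as well.

In the computations below, each correction term from \eqref{eq:R1} or \eqref{eq:R2} ends with a $\psi$ followed only by dots. It therefore vanishes in the cokernel. Modulo such terms, a dot on $F_i$ passes through $\psi_i'$ with sign $(-1)^{i(\mu+j)}$, and a dot on $F_j$ passes with sign $(-1)^{ij(\mu+j)}$. These are the required signs.

On $F_jJF_iF_k$ we have
\[
(\psi')^{[2]}=(-1)^{ijk\mu}\,\tau_2\tau_1\circ F_j\psi^{[2]}.
\]
The sign is symmetric in $i$ and $k$. Hence the second relation of \eqref{eq:red} for $\psi'$ follows from that for $\psi$ and from \eqref{eq:R2}.

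Finally, the red structure of $\Phi_j\Phi_kJ$ is induced by $\tau_1\tau_2\circ F_jF_k\psi_i$. By \eqref{eq:R2}, the crossing of $F_j$ and $F_k$ passes through it with sign $(-1)^{ijk\mu}$. This equals the required sign $(-1)^{ijk(\mu+j+k)}$.
\end{proof}

Call every red object $0$-regular. Call $J$ $(m+1)$-regular if all $\psi_j$ are inflations and all $\Phi_jJ$ are $m$-regular, and \emph{regular} if this holds for all $m$. By the $3\times3$ lemma, $m$-regular objects are closed under extensions and $\Phi_j$ is exact on $1$-regular objects. So the regular red objects form an exact category $\Red(\N)$. For a word $W$, the iterate $\Phi_WJ$ is a quotient of $WJ$, so the relations of $\R$ hold on it. Thus $\Red(\N)$ is an exact left module, in which $F_j$ acts by $\Phi_j$.

Let $\N_1\times\N_2\to\N_3$ be a biexact functor between exact bimodules which is balanced over the inner actions and equivariant for the outer ones. If $J,J'$ are red of weights $\mu,\mu'$, then $\psi J'\circ J\psi$ makes $JJ'$ red of weight $\mu+\mu'$. Indeed, its $\psi^{[2]}$ is the composite of those of $J$ and $J'$ times $(-1)^{p(i)p(k)p(\mu)p(\mu')}$, which is symmetric in $i,k$.

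\begin{lemma}\label{lem:Leibniz}
If $J$ and $J'$ are regular, then so is $JJ'$, and there are natural conflations of red objects
\begin{equation}\label{eq:Leibniz}
J\,\Phi_j(J')\xrightarrow{\ \iota_j\ }\Phi_j(JJ')\longrightarrow\Phi_j(J)\,J',
\end{equation}
where $\iota_j$ is induced by $\psi_jJ'$ and the second map by the identity of $F_jJJ'$.
\end{lemma}

\begin{proof}
The inflations $JJ'F_j\to JF_jJ'\to F_jJJ'$ give the conflation. The red structures of its last two terms are induced by the same map. For $\iota_j$, we compare two maps $JF_jJ'F_i\to F_iF_jJJ'$. They differ by one use of the second relation of \eqref{eq:red} for $J$, and by one interchange of $\psi_j$ for $J$ with $\psi_i$ for $J'$. In the notation of the preceding proof, the sign is $(-1)^{ij\mu\mu'}$. It equals the required sign $(-1)^{ij\mu(\mu+\mu'+j)}$. Now $JJ'$ is $m$-regular by induction on $m$.
\end{proof}

\subsection{The supercategory $\tR$}
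Let $\tR$ be the monoidal supercategory obtained from $\R$ by adjoining \emph{red letters} $[\mu]$ for $\mu\in\Q$, and morphisms $\psi_i\colon[\mu]F_i\to F_i[\mu]$ subject to \eqref{eq:red}. The letters $F_i$ are \emph{black}. A bijection between two words, matching equal letters, is \emph{allowed} if no red letter moves to the left of a letter which preceded it.

\begin{lemma}\label{lem:basis}
Monomials in the dots, times one reduced diagram for each allowed bijection, form a basis of $\HOM(b,b')$. Any diagram is a combination of basis elements with at most as many crossings, where each $\psi$ counts as a crossing.
\end{lemma}

\begin{proof}
If three strands of a diagram form a braid move, only the one starting on the left can be red. So the move is governed by \eqref{eq:R2} or \eqref{eq:red}. Two strands which cross twice are both black. Hence the usual straightening by induction on the number of crossings applies.

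For independence, add two isolated vertices $\infty_0,\infty_1$ of parities $0,1$ to $I$. Sending $[\mu]\mapsto F_{\infty_{p(\mu)}}$ and $\psi\mapsto\tau$ respects the relations. It takes our elements to distinct elements of a basis of the larger quiver Hecke superalgebra.
\end{proof}

An \emph{$\tR$-module} is a contravariant functor from $\tR$ to graded superspaces. We identify a word with the projective module it represents, and denote convolution of modules by juxtaposition. By Lemma \ref{lem:basis},
\begin{equation}\label{eq:shuffle}
(NN')(b)=\bigoplus N(b')\otimes N'(b''),
\end{equation}
up to shifts. The sum runs over the splittings of $b$ into complementary subwords for which $b\to b'b''$ is allowed. In particular, convolution is exact.

For example, $(F_iN)(b)$ has one summand $\Bbbk[x]\otimes N(b\setminus k)$ for each position $k$ of $b$ occupied by $F_i$. It comes from the diagram $c_k\colon b\to F_i(b\setminus k)$ which moves this letter to the far left. Put $(\operatorname{Res}_iN)(b)=N(bF_i)$. This is a module over $\tR\otimes\Bbbk[x]$.

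\begin{lemma}\label{lem:Mackey}
In $\operatorname{Res}_i(F_iN)$, the summands for which $k$ is not the last position form a submodule. The quotient $N'$ is isomorphic, as an $\tR$-module and up to a shift on each weight component, to $\Bbbk[x]\otimes N$.
\end{lemma}

\begin{proof}
The submodule is the image of $F_i\operatorname{Res}_iN$. Modulo it, the long crossing $bF_i\to F_ib$ supercommutes with the generating morphisms of $b$. For $x$ this is \eqref{eq:R1}. For $\tau$ it is \eqref{eq:R2}, since $p(j)p(k)(p(j)+p(k))$ is even. For $\psi_j$ it is \eqref{eq:red}, since $p(j)p(\mu)(p(j)+p(\mu))$ is even.
\end{proof}

The \emph{depth} of a word containing a red letter is the number of letters after its last red letter. Morphisms do not increase depth, so the values of a module on words of depth $>m$ form a submodule. For $b$ of depth $m$, let $\ol b$ be the quotient of $b$ by this submodule. By \eqref{eq:shuffle}, $\ol{b}\,Y=\ol{bY}$ for a black word $Y$.

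A module supported in depth $>m$ has a resolution by words of depth $>m$. It follows that in the derived category
\begin{equation}\label{eq:strata}
\HOM\bigl(\ol{b[\mu]Y},\ol{b'[\mu]Y'}\bigr)=\HOM(b,b')\otimes\HOM(Y,Y')\quad\text{if }|Y|\ge|Y'|.
\end{equation}
In particular this vanishes if $|Y|>|Y'|$.

\begin{lemma}\label{lem:std}
The red object $[\mu]$ is regular, and $\Phi_W[\mu]=\ol{W[\mu]}$ for every black word $W$. Thus we have exact sequences
\begin{equation}\label{eq:ses}
0\to\ol{W[\mu]}\,F_i\xrightarrow{\ \psi_i\ }F_i\,\ol{W[\mu]}\to\ol{F_iW[\mu]}\to0.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|W|$. By \eqref{eq:shuffle}, the middle term is supported in depths $0$ and $1$, and its part of depth $0$ is $\ol{F_iW[\mu]}$. Its value on $W'[\mu]F_i$ consists only of the summand of the long crossing. The map $\psi_i$ is induced by that crossing. By Lemma \ref{lem:Mackey} it is an isomorphism onto the part of depth $1$.
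\end{proof}

The next lemma adapts the comparison of induction and coinduction in \cite{LV11}.

\begin{lemma}\label{lem:coind}
Let $X$ be a black word, and let $L$ be a module supported in depth $<|X|$. Then $\HOM(L,XN)=0$ in the derived category, for every module $N$.
\end{lemma}

\begin{proof}
Let $b$ have $n$ letters. By Lemma \ref{lem:basis}, $\operatorname{Res}_ib$ is free on the diagrams $d_l\colon(b\setminus l)F_i\to b$ which move the last letter to position $l$. So $\operatorname{Res}_i$ has an exact right adjoint, given by $(\operatorname{Coind}N')(b)=\bigoplus_lN'(b\setminus l)$.

Lemma \ref{lem:Mackey} gives a map $F_iN\to\operatorname{Coind}N'$. Its component from the summand $k$ to the summand $l$ is computed from $c_kd_l$, which has $(k-1)+(n-l)$ crossings. At least $n-1$ crossings are needed to move the last letter to the far left. So this component vanishes for $k<l$, and it is invertible for $k=l$. Hence $F_iN\simeq\operatorname{Coind}N'$, and
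\[
\HOM(L,F_iN)\simeq\HOM_{\tR\otimes\Bbbk[x]}(\operatorname{Res}_iL,N').
\]
By the two-term bimodule resolution of $\Bbbk[x]$, the right side vanishes if $\HOM_{\tR}(\operatorname{Res}_iL,\Bbbk[x]\otimes N)$ does. Since $\operatorname{Res}_i$ lowers depth by one, the lemma follows by induction on $|X|$.
\end{proof}

\section{The bimodules $\B_n$}

In this section, we lift the iterated coproducts of $H$.

Let $n\ge1$, $\lambda\in\Q$ and $\mu=(\mu_1,\dots,\mu_n)\in\Q^n$. Let $(\B_n)_\lambda^\mu$ be the thick subcategory of the derived category of $\tR$-modules generated by the words
\[
X_1[\mu_1]X_2\cdots[\mu_{n-1}]X_n,\qquad X_k\text{ black},\quad\textstyle\sum\wt X_k=\sum\mu_k-\lambda .
\]
Multiplication on the two sides makes $\B_n$ a bimodule, with left label $\lambda$ and right label $\mu_n$. We have $\B_1=\U$, and we put $\B=\B_2$. Let $o_\mu$ be the word without black letters.

The \emph{standard modules} are $\ol{W_1[\mu_1]}\cdots\ol{W_{n-1}[\mu_{n-1}]}\,W_n$. Call $(\wt X_k)_k$ the shape of a word. By \eqref{eq:shuffle}, a standard module is supported on one shape, where its values are $\bigotimes\HOM(X_k,W_k)$. Let $\B_n^\st$ be the closure of the standard modules under $q^{\pm1}$, $\Pi$, extensions and direct summands. By \eqref{eq:ses}, it is an exact bimodule.

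By Lemma \ref{lem:basis}, each word is filtered by sums of standard modules. The one of its own shape is the top quotient, and the others have black letters further to the right. Each component of $\B_n$ involves finitely many shapes. So every object of $\B_n^\st$ has a finite projective resolution in $\B_n^\st$, and $\B_n=D^b(\B_n^\st)$.

Write $\B^\mu$ for the subbimodule of $\B$ with red letter $[\mu]$.

\begin{proposition}\label{prop:univ}
For an exact bimodule $\N$, evaluation at $[\mu]$ is an equivalence from the category of exact bimodule functors $(\B^\mu)^\st\to\N$ to $\Red(\N)_\mu$.
\end{proposition}

\begin{proof}
By the definition of $\tR$, a red object $J$ is the same as a bimodule functor on words. This is the same as a bimodule functor $\B^\mu\to D^b(\N)$ sending words into $\N$. If $J$ is regular, then \eqref{eq:ses} and induction show that $\ol{W[\mu]}$ is sent to $\Phi_WJ$. So $(\B^\mu)^\st$ is sent into $\N$. Conversely, exact bimodule functors preserve regularity.
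\end{proof}

The action $\Phi$ on $\Red(\N)$ is natural in $\N$. By Proposition \ref{prop:univ} it comes from a right action on $\B^\st$ by exact bimodule functors. Explicitly, $F_j^{(1)}\colon\B^{\mu-\alpha_j}\to\B^\mu$ corresponds to the red object $\Phi_j[\mu]$. Thus $\B$ has one left action and two right actions, and
\[
o_{\mu-\wt W,\,\nu-\wt Y}\,W^{(1)}Y^{(2)}=\ol{W[\mu]Y}.
\]
By \eqref{eq:strata}, the right $\U\otimes\U$-module $\B$ has a semiorthogonal decomposition into the free (that is, representable) modules generated by the $o_{\mu,\nu}$. For left modules $\C,\D$, put
\[
\C\odot\D=\B\otimes_{\U\otimes\U}(\C\otimes\D).
\]

We need two more decompositions. Let $\mathcal I^m\subset\B$ be generated by the objects $XN$ with $X$ black and $|X|=m$. It is stable under both right actions. Let $\mathcal L^{m}$ (resp.\ $\mathcal K^{m}$) be generated by the $\ol{W[\mu]Y}$ with $|W|<m$ (resp.\ $|Y|<m$). It is stable under the second (resp.\ first) right action. We have
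\begin{equation}\label{eq:orth}
\HOM(\mathcal I^m,\mathcal L^m)=0,\qquad\HOM(\mathcal K^m,\mathcal I^m)=0.
\end{equation}
The first equality is the Yoneda lemma and the second is Lemma \ref{lem:coind}. Each of the two pairs generates $\B$. Indeed, by \eqref{eq:ses},
\begin{equation}\label{eq:cones}
\begin{aligned}
&\text{the cone of }W[\mu]Y\to\ol{W[\mu]Y}\text{ lies in }\mathcal L^{|W|},\\
&\text{the cone of }\ol{W[\mu]}\,Y\to Y\,\ol{W[\mu]}\text{ lies in }\mathcal K^{|Y|}.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:right}
Convolution is an equivalence $\U\odot\B_{n-1}\to\B_n$.
\end{proposition}

\begin{proof}
The source is the contraction of $\B$ with $\B_{n-1}$ along the second right action. It is generated by the objects $X[\mu]\otimes b$, and also by the objects $\ol{W[\mu]}\otimes b'$, where $b,b'$ are words. We claim that
\[
\HOM\bigl(X[\mu]\otimes b,\ \ol{W[\mu]}\otimes b'\bigr)=\HOM(X,W)\otimes\HOM(b,b').
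\]
For $|X|>|W|$, use \eqref{eq:orth} and Lemma \ref{lem:sod}. For $|X|\le|W|$, use \eqref{eq:strata} and Lemma \ref{lem:sod}, first to replace $X[\mu]$ by $\ol{X[\mu]}$ through \eqref{eq:cones}, and then to compute.

By \eqref{eq:shuffle}, the same elements describe the morphisms between the images in $\B_n$. So the functor is fully faithful. Its image contains all words.
\end{proof}

Hence $\B_n$ has one left and $n$ right actions, all preserving $\B_n^\st$. By Lemma \ref{lem:sod} and induction,
\begin{equation}\label{eq:free}
\parbox{0.82\textwidth}{the right $\U^{\otimes n}$-module $\B_n$ has a semiorthogonal decomposition into the free modules generated by the $o_\mu$, $\mu\in\Q^n$.}
\end{equation}
We call these pieces the \emph{strata}.

\begin{proposition}\label{prop:assoc}
There is an equivalence $\B\odot\U\to\B_3$ which is equivariant for all four actions and sends $o_{\mu_1+\mu_2,\mu_3}\otimes o_{\mu_1,\mu_2}$ to $o_{\mu_1,\mu_2,\mu_3}$.
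\end{proposition}

\begin{proof}
In the situation of Lemma \ref{lem:Leibniz}, consider the category of additive bifunctors $\Red(\N_1)\times\Red(\N_2)\to\Red(\N_3)$. It is an exact module, with a left action by postcomposition with $\Phi$ and two right actions by precomposition. Let $P$ be the bifunctor $(J,J')\mapsto JJ'$.

The maps $\iota_j$ are induced by the $\psi_j$ of $J$, so they satisfy \eqref{eq:red}. They make $P$ a red object for the left action and the second right action. The conflation \eqref{eq:Leibniz} gives $\Phi_jP\simeq PF_j^{(1)}$. This is an isomorphism of red objects, because both red structures are induced by $\tau\circ F_j\psi_i$ on $F_jJF_iJ'$. It is compatible with $x$ and $\tau$, because it is induced by the identity of $F_jJJ'$. So $P$ is regular, and Proposition \ref{prop:univ} gives a balanced equivariant functor
\[
\B^\st\times\Red(\N_1)\times\Red(\N_2)\to\Red(\N_3),
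\]
natural in the $\N_k$.

Apply this to the convolution $\B^\st\times\B^\st\to\B_3^\st$ and the red letters $[\mu_1],[\mu_2]$. We get an exact functor $\B^\st\to\Red(\B_3^\st)$. It is equivariant for the left action and, by naturality, for the two right actions. By Proposition \ref{prop:univ} this is an equivariant functor $a\colon\B\odot\U\to\B_3$.

The source of $a$ is the contraction of $\B$ with $\B$ along the first right action. For a word $b=X[\mu_1]X'$ with left label $\kappa$, put $S(b)=[\kappa]\otimes b$. Then
\[
a(S(b))=\Phi_X\bigl([\mu_1]\,\Phi_{X'}[\mu_2]\bigr).
\]
This is a quotient of $b[\mu_2]$ by images of modules of positive depth. By \eqref{eq:Leibniz} it is supported in depth $0$. Hence $a(S(b)Y)=\ol{b[\mu_2]Y}$, functorially in $b$ and $Y$.

By Lemma \ref{lem:sod} and \eqref{eq:strata}, the objects $S(b)Y$ with $|Y|=m$ generate the pieces of a semiorthogonal decomposition of $\B\odot\U$. Their images do the same for $\B_3$, and $a$ is an equivalence on each piece. By \eqref{eq:cones}, the cone of $S(b)Y\to YS(b)$ lies in the subcategory generated by the pieces with $m<|Y|$. There are no morphisms from those pieces to $YS(b)$, by \eqref{eq:orth} and Lemma \ref{lem:sod}. The same holds after applying $a$, by Lemma \ref{lem:coind}.

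Consequently $\HOM(S(b')Y',YS(b))$ vanishes for $|Y'|\ne|Y|$ and equals $\HOM(S(b')Y',S(b)Y)$ otherwise, both before and after applying $a$. The objects $S(b')Y'$ generate, and so do the objects $YS(b)$. Thus $a$ is fully faithful, and its image generates $\B_3$.
\end{proof}

Contracting with three modules, we obtain
\begin{equation}\label{eq:assoc}
(\C_1\odot\C_2)\odot\C_3\simeq\C_1\odot(\C_2\odot\C_3),
\end{equation}
naturally in the $\C_k$. So every bracketing of $n$ copies of $\U$ is equivalent to $\B_n$, compatibly with all actions and with the objects $o_\mu$.

\section{Rigidity}

A \emph{pointed} module is a module with a chosen object in the component where all labels are zero. We point $\B_n$ by $o_0$. A contraction of pointed modules is pointed. In this section, we prove that the pointed module $\B_n$ has no symmetries.

For $\mu\in\Q^n$, let $\mu-\alpha_i^{(k)}$ be obtained by subtracting $\alpha_i$ from the $k$-th entry. By \eqref{eq:ses}, $F_io_\mu$ has a filtration whose subquotients, from bottom to top, are shifts of
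\begin{equation}\label{eq:flag}
o_{\mu-\alpha_i^{(k)}}F_i^{(k)},\qquad k=n,\dots,1.
\end{equation}
These are its components in the strata. Each has graded endomorphism ring $\Bbbk[x]$, so its automorphisms of degree zero are scalars.

\begin{lemma}\label{lem:flag}
Let $\N$ be an exact module with one left and $n$ right actions, and let $f,f'\colon\B_n^\st\to\N$ be exact equivariant functors. Then the equivariant morphisms $f\to f'$ correspond bijectively to the families $u_\mu\colon f(o_\mu)\to f'(o_\mu)$ with the following property: each $F_iu_\mu$ respects the filtrations and induces $u_{\mu-\alpha_i^{(k)}}F_i^{(k)}$ on the $k$-th subquotient.
\end{lemma}

\begin{proof}
For $n=1$ the condition is $F_iu_\mu=u_{\mu-\alpha_i}F_i$, and the assertion is clear. For $n>1$ we use $\B_n\simeq\B_{n-1}\odot\U$. By Proposition \ref{prop:univ}, $f$ is the same as an exact equivariant functor $\B_{n-1}^\st\to\Red(\N)$. This functor sends $o_{\mu_1,\dots,\mu_{n-1}}$ to the red object $(f(o_\mu))_{\mu_n}$. Its map $\psi_i$ is the inclusion of the bottom step of the filtration, and $\Phi_i$ is the quotient by that step. So the condition for $k=n$ says that $u$ consists of morphisms of red objects. The remaining conditions are those for $\B_{n-1}$, and we conclude by induction.
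\end{proof}

\begin{theorem}\label{th:rigid}
The space of pointed equivariant autoequivalences of $\B_n$ is contractible.
\end{theorem}

\begin{proof}
Let $f$ be such an autoequivalence. The component of $\B_n$ containing $o_\mu$ is $D^b(\V)$, so $f(o_\mu)$ is a shift of $o_\mu$. Hence $f$ preserves the strata. Comparing the components \eqref{eq:flag} of $F_if(o_\mu)$ and $f(F_io_\mu)$, we see that the shifts for $\mu$ and $\mu-\alpha_i^{(k)}$ agree. The shift is trivial for $\mu=0$, and therefore for all $\mu$. So $f$ preserves $\B_n^\st$. Since $\B_n=D^b(\B_n^\st)$, our space is an ordinary groupoid of exact functors. It remains to find a unique pointed isomorphism $f\simeq\mathrm{id}$.

Choose isomorphisms $u_\mu\colon f(o_\mu)\to o_\mu$, with $u_0$ the given one. On the $k$-th subquotient, $F_iu_\mu$ induces $u_{\mu-\alpha_i^{(k)}}F_i^{(k)}$ times a scalar $a_{i,k}(\mu)\in\Bbbk^\times$. We regard $a$ as a $1$-cochain on the standard cubical decomposition of $\Q^n\otimes\mathbb R$. We claim that it is a cocycle:
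\begin{equation}\label{eq:cocycle}
a_{j,l}(\mu)\,a_{i,k}(\mu-\alpha_j^{(l)})=a_{i,k}(\mu)\,a_{j,l}(\mu-\alpha_i^{(k)})
\quad\text{for }(i,k)\ne(j,l).
\end{equation}

Put $\mu'=\mu-\alpha_i^{(k)}-\alpha_j^{(l)}$. Using \eqref{eq:flag} twice, we find a subquotient $T$ of $F_iF_jo_\mu$ and a subquotient $T'$ of $F_jF_io_\mu$ which are shifts of $o_{\mu'}F_i^{(k)}F_j^{(l)}$ and $o_{\mu'}F_j^{(l)}F_i^{(k)}$. On $T$ and $T'$, the map induced by $u_\mu$ is the map induced by $u_{\mu'}$ times the left and the right side of \eqref{eq:cocycle}, respectively. The maps induced by $u_\mu$ commute with $\tau o_\mu$. Those induced by $u_{\mu'}$ commute with every morphism $T\to T'$, because the stratum is free. So it is enough to show that $\tau o_\mu$ induces a nonzero morphism between $T$ and $T'$, in one direction or the other.

If $i\ne j$, then $T$ and $T'$ are the full components in the stratum $\mu'$. The induced map is nonzero because $\tau^2=\mathcal Q_{ij}\ne0$.

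If $i=j$, then the component of $F_iF_io_\mu$ in that stratum is an extension with terms $T$ and $T'$. Say $T$ is the subobject. The dots preserve $T$. If the induced map $T\to T'$ were zero, then $\tau$ would restrict to an endomorphism of $T$ of negative degree, hence to zero. This contradicts $\tau x_2=\epsilon x_1\tau+1$. The claim is proved.

Since $\Q^n\otimes\mathbb R$ is connected and simply connected, there is a unique rescaling of the $u_\mu$ with $\mu\ne0$ which makes $a=1$. Lemma \ref{lem:flag} completes the proof.
\end{proof}

\section{The modules $\cP_n$}

In this section, we attach a module to a polygon. Let $\mathbf 1$ be the right module which is $D^b(\V)$ at the label $0$ and zero elsewhere. Put
\[
\cP_n=\mathbf 1\otimes_\U\B_n .
\]
This is a pointed module with $n$ right actions.

\subsection{The antipode}

\begin{lemma}\label{lem:bigon}
The functor $\U(-\mu,\nu)\to\cP_2^{\mu,\nu}$, $Y\mapsto o_{\mu,-\mu}Y^{(2)}$, is an equivalence.
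\end{lemma}

\begin{proof}
By Lemma \ref{lem:basis}, $\HOM(X[\mu]Y,X'[\mu]Y')=\HOM(X,X')\otimes\HOM(Y,Y')$ when $|Y|\le|Y'|$. So the bimodule $\B^\mu$ has a semiorthogonal decomposition into the free bimodules generated by the $o_{\mu,\nu'}$, $\nu'\in\Q$. Apply Lemma \ref{lem:sod} to the left action. Contraction with $\mathbf 1$ kills every piece except the one with $\mu+\nu'=0$.
\end{proof}

By the Yoneda lemma, the first action on $\cP_2$ is therefore given by an enriched functor $\s$ from $\U$ to itself which reverses composition and sends $\lambda$ to $-\lambda$. In other words,
\begin{equation}\label{eq:P2}
\cP_2^{\mu,\nu}=\U(-\mu,\nu),\qquad N\,W^{(1)}Y^{(2)}=\s(W)\,N\,Y.
\end{equation}
For $\lambda=\sum n_i\alpha_i$, let $K_\lambda\in\U(\lambda,\lambda)=D^b(\V)$ be the invertible object
\[
K_\lambda=q^{\sum n_i(\alpha_i|\alpha_i)}\,\Pi^{p(\lambda)}\,\Bbbk\,\bigl[\textstyle2\sum n_i\bigr].
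\]

\begin{proposition}\label{prop:antipode}
The enriched functor $\s^2$ is isomorphic to the conjugation $1_\lambda W1_{\lambda'}\mapsto K_\lambda^{-1}WK_{\lambda'}$, by an isomorphism which is the identity on objects. In particular, $\s$ is an equivalence.
\end{proposition}

\begin{proof}
Take \eqref{eq:ses} with $W$ empty. The dot is an endomorphism of this sequence, and its middle term becomes zero in $\cP_2$. This gives isomorphisms, commuting with the dots,
\begin{equation}\label{eq:s}
\s(F_i1_\lambda)\simeq q^{(\alpha_i|\lambda)}\Pi^{p(i)p(\lambda)}\,F_i1_{\alpha_i-\lambda}\,[1].
\end{equation}
Hence $\s^2(F_i1_\lambda)\simeq q^{(\alpha_i|\alpha_i)}\Pi^{p(i)}F_i1_\lambda[2]\simeq K_{\lambda-\alpha_i}^{-1}F_iK_\lambda$.

Let $\mathsf t$ be $\s^2$ followed by the inverse conjugation. Choose isomorphisms $\mathsf t(F_i1_\lambda)\simeq F_i1_\lambda$ commuting with the dots. The functor $\mathsf t$ preserves words, so it is determined by its restriction to words. Through the chosen isomorphisms, that restriction is determined by its values on $x$ and $\tau$. We have $\mathsf t(x)=x$. The part of $\HOM(F_iF_j,F_jF_i)$ of lowest degree is spanned by $\tau$, so $\mathsf t(\tau)=c_{ij}(\lambda)\tau$ on $F_iF_j1_\lambda$ for some scalars $c_{ij}(\lambda)$.

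The relations \eqref{eq:R1} give $c_{ii}(\lambda)=1$ and $c_{ij}(\lambda)c_{ji}(\lambda)=1$. Thus $c$ is a $\Bbbk^\times$-valued $2$-cochain on the cubical decomposition of $\Q\otimes\mathbb R$. The relation \eqref{eq:R2} for distinct $i,j,k$ says that it is a cocycle. So it is a coboundary, and rescaling the chosen isomorphisms makes $c=1$. Hence $\mathsf t\simeq\mathrm{id}$.
\end{proof}

Define a module $\A$ with two left actions, pointed by $1_0$, by
\[
\A_{\mu,\nu}=\U(\nu,-\mu),\qquad(W,Y)\cdot N=Y\,N\,\s^{-1}(W).
\]
By Proposition \ref{prop:antipode}, the functor
\begin{equation}\label{eq:swap}
N\longmapsto\s(N)K^{-1}
\end{equation}
is a pointed autoequivalence of $\cP_2$, and also of $\A$, which interchanges the two actions. By \eqref{eq:P2}, contracting the second action of $\cP_2$ with the first action of $\A$ gives the pointed bimodule $\U$. By \eqref{eq:swap}, the same is true for any choice of one action on each.

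\subsection{Polygon modules}

\begin{proposition}\label{prop:polygon}
Let $m,n\ge1$.
\begin{enumerate}[{\rm(a)}]
\item The spaces of pointed equivariant autoequivalences of $\cP_{n+1}$ and of $\A$ are contractible.
\item There is a pointed autoequivalence of $\cP_{n+1}$ which permutes the actions cyclically by one step.
\item Contracting the last action of $\cP_{m+1}$ and the first action of $\cP_{n+1}$ with the two actions of $\A$ gives the pointed module $\cP_{m+n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:right},
\begin{equation}\label{eq:PB}
\cP_{n+1}\simeq\cP_2\otimes_\U\B_n .
\end{equation}
So $\cP_{n+1}$ is $\B_n$, with the left action turned into a right action by the equivalence $\s$. In the same way, $\A$ is obtained from $\B_1$. Thus (a) follows from Theorem \ref{th:rigid}.

We have $\mathbf 1\otimes_\U(\C\odot\D)=\cP_2\otimes_{\U\otimes\U}(\C\otimes\D)$, and by \eqref{eq:swap} this is symmetric in $\C$ and $\D$. Take $\C=\U$ and $\D=\B_n$, and apply \eqref{eq:assoc}. This gives (b).

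By \eqref{eq:PB}, contracting the first action of $\cP_{n+1}$ with $\A$ gives $\B_n$. Contracting the last action of $\B_{m+1}$ with $\B_n$ gives $\B_{m+n}$, by Proposition \ref{prop:right}. This proves (c).
\end{proof}

\begin{definition}
A \emph{polygon module} for an oriented polygon with $n\ge3$ sides is a pointed module, with one right action for each side, which is equivalent to $\cP_n$ when the sides are numbered in cyclic order. An \emph{arc module} for an arc is a pointed module, with one left action for each of the two sides of the arc, which is equivalent to $\A$.
\end{definition}

The equivalences are not part of the data. By Proposition \ref{prop:polygon}(b) and \eqref{eq:swap}, these notions do not depend on the numbering. By (a), the space of polygon modules for a given polygon is contractible, and so is the space of arc modules for a given arc.

\section{Supercategorification via marked surfaces}\label{sec:surf}

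\subsection{The supercategory $\F(\Sigma)$}
A \emph{marked surface} is a compact oriented surface $\Sigma$ without closed components, with a finite set $M\subset\partial\Sigma$ meeting every boundary circle. We exclude components which are discs with fewer than three marked points. The components of $\partial\Sigma\setminus M$ are the \emph{boundary segments}. Let $\MCG(\Sigma)$ be the group of isotopy classes of diffeomorphisms fixing $\partial\Sigma$ pointwise.

A \emph{filling system} $\Gamma$ is an isotopy class of finite sets of arcs, with endpoints in $M$ and disjoint interiors, which cut $\Sigma$ into polygons with at least three sides. The filling systems form a poset under inclusion, and this poset is contractible \cite{Ha86,Pe04}.

Choose a polygon module for each polygon of $\Gamma$ and an arc module for each arc. Contract along both sides of every arc. The result is a pointed module $\F(\Sigma,\Gamma)$ with one right action for each boundary segment.

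\begin{theorem}\label{th:main}
Let $\Sigma$ be a marked surface.
\begin{enumerate}[{\rm(a)}]
\item There is a pointed module $\F(\Sigma)$, with one right $\U$-action for each boundary segment, which is canonically equivalent to $\F(\Sigma,\Gamma)$ for every filling system $\Gamma$.
\item The group $\MCG(\Sigma)$ acts coherently on $\F(\Sigma)$ by equivariant autoequivalences. An element $\phi$ acts by the relabelling $\F(\Sigma,\Gamma)\to\F(\Sigma,\phi\Gamma)$.
\item If a marked surface $\Sigma'$ is obtained from $\Sigma$ by identifying two boundary segments, then
\[
\F(\Sigma')\simeq\F(\Sigma)\otimes_{\U\otimes\U}\A,
\]
equivariantly for $\MCG(\Sigma)\to\MCG(\Sigma')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the category whose objects are the filling systems, and whose morphisms $\Gamma\to\Gamma'$ are the $\phi\in\MCG(\Sigma)$ with $\phi\Gamma\supset\Gamma'$. Its classifying space is $B\MCG(\Sigma)$, because the poset of filling systems is contractible.

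Let $Z^+(\Gamma)$ be the space of all assignments of an arbitrary pointed module to each polygon and to each arc, with one right, respectively left, action for each side. Relabelling, and contracting along the arcs which are removed, make $Z^+$ a functor on $\mathcal G$. This uses only that contractions are colimits and can be performed in stages. For the same reason, contraction along all arcs is a map from $\operatorname{colim}_{\mathcal G}Z^+$ to the space $\mathcal X$ of pointed modules with one right action for each boundary segment.

Let $Z(\Gamma)\subset Z^+(\Gamma)$ be the connected component consisting of polygon modules and arc modules. It is contractible. If $\Gamma'\subset\Gamma$, then each polygon of $\Gamma'$ is cut into polygons of $\Gamma$ by noncrossing diagonals. So $Z$ is a subfunctor of $Z^+$, by Proposition \ref{prop:polygon}(c). We obtain a map
\[
B\MCG(\Sigma)\simeq\operatorname{colim}_{\mathcal G}Z\longrightarrow\mathcal X .
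\]
Such a map is exactly a pointed module with a coherent action of $\MCG(\Sigma)$. Its restriction to the contractible poset of filling systems gives the canonical equivalences. This proves (a) and (b).

For (c), add the image of the two segments to a filling system of $\Sigma$. This gives a filling system of $\Sigma'$ with the same polygons, compatibly with inclusions and mapping classes. Now contract along the new arc last.
\end{proof}

\subsection{Grothendieck group}
From now on $\Sigma$ is connected. Fix a boundary segment $s_0$ and a filling system $\Gamma_0$ with only one polygon. Let $E$ be the set consisting of the arcs of $\Gamma_0$ and the boundary segments other than $s_0$. The surface retracts onto their union. So $E$ freely generates the groupoid $\pi_1(\Sigma,M)$, and $r=|E|$ is the rank of $H_1(\Sigma,M)$.

By \eqref{eq:K0}, \eqref{eq:free} and \eqref{eq:ses}, we have $[\B_n]=H^{\otimes n}$, and $H$ acts on the left through the iterated coproduct. The equivalences \eqref{eq:assoc} induce the identity on $H^{\otimes n}$, since they fix the $o_\mu$. By \eqref{eq:s}, $\s$ induces the antipode $S(f_i)=-k_i^{-1}f_i$. By \eqref{eq:PB}, $[\cP_n]$ is the module of coinvariants of $H^{\otimes n}$. Finally $[\A]=H$, and \eqref{eq:swap} induces $h\mapsto S(h)K^{-1}$, where $K=\sum[K_\lambda]$ is grouplike.

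We may thus repeat the construction of $\F(\Sigma,\Gamma)$ with these $H$-modules and with tensor products over $H$. Call the result $V(\Sigma,\Gamma)$. Removing an arc gives an isomorphism, by the proof of Proposition \ref{prop:polygon}(c). These isomorphisms involve only the Hopf algebra $H$ and the element $K$.

\begin{theorem}\label{th:K}\hfill
\begin{enumerate}[{\rm(a)}]
\item The sum of all components of $\F(\Sigma)$ has a semiorthogonal decomposition with one piece
\[
K^b\bigl(\Proj(R(\beta_1)\otimes\cdots\otimes R(\beta_r))\bigr)
\]
for each $(\lambda_1,\beta_1,\dots,\lambda_r,\beta_r)\in(\Q\times\Q^+)^r$. Hence $[\F(\Sigma)]\simeq H^{\otimes r}$.
\item For every $\Gamma$, the natural map $V(\Sigma,\Gamma)\to[\F(\Sigma)]$ is an isomorphism. These maps commute with removal of arcs and with $\MCG(\Sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:PB} we may take the polygon module for $\Gamma_0$ to be $\B_n$, with $s_0$ corresponding to the left action. Apply Lemma \ref{lem:sod} to \eqref{eq:free}. The piece indexed by $\mu$ is a tensor product. It has one factor $\A_{\mu_s,\mu_{s'}}$ for each arc with sides $s,s'$, and one factor $\bigoplus_\nu\U(\mu_s,\nu)$ for each boundary segment $s\ne s_0$. Together with \eqref{eq:K0}, this proves (a), and also (b) for systems with one polygon. The compatibilities in (b) hold by construction. Every filling system contains one with a single polygon, so (b) follows in general.
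\end{proof}

To recover the formula of the Introduction, let $\Gamma$ cut $\Sigma$ into two polygons, one of which is a triangle whose sides are arcs $c,a,b$ in cyclic order. Identify each copy of $[\A]$ with $H$ so that one side acts by left multiplication. For $a$ and $b$ take the side facing the triangle, and for $c$ take the other side. The triangle contracted with the arc module of $c$ is $\B$, and in $[\B]$ we have $x\cdot o=o\cdot\Delta(x)$. So the passage from $\Gamma\setminus\{a\}$ to $\Gamma\setminus\{c\}$ is
\[
x_c\otimes y_b\longmapsto\sum(x_{(1)})_a\otimes(x_{(2)}y)_b,
\]
after rescaling the weight components of both sides by units $\pm q^m\pi^\varepsilon$.

\subsection{Faithfulness}
Fix $i\in I$. Let $\F_1$ be the component of $\F(\Sigma)$ with label $\alpha_i$ at $s_0$ and label $0$ at the other boundary segments. As in \cite{LOT13}, a single strand is enough to detect mapping classes.

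\begin{theorem}\label{th:faithful}
If $\phi\in\MCG(\Sigma)$ fixes every object of $\F_1$ up to isomorphism and shift, then $\phi=1$.
\end{theorem}

\begin{proof}
We first describe $\F_1$ in terms of a filling system $\Gamma$. Each nonzero factor in the bar construction has a weight in $\Q^+$. This weight is the sum of the labels for a polygon module, minus that sum for an arc module, and $\lambda'-\lambda$ for $\U(\lambda,\lambda')$. The weights add up to the sum of the boundary labels, which is $\alpha_i$. So exactly one factor has weight $\alpha_i$, and all others are equivalent to $D^b(\V)$.

Hence $\F_1$ is the colimit of a diagram over a graph $G_\Gamma$. A vertex of $G_\Gamma$ is a polygon or an arc, together with a labelling for which that polygon or arc has weight $\alpha_i$ and all others have weight $0$. An edge joins an arc to an adjacent polygon, and changes the label of the side between them by $\alpha_i$. Thus $G_\Gamma$ is a nonempty covering of the incidence graph of arcs and polygons. The categories at the arc vertices are equivalent to $K^b(\Proj\Bbbk[x])$, and the edges map to them by equivalences. Removing arcs from $\Gamma$ contracts finite subtrees of $G_\Gamma$, and replaces the diagram on each of them by its colimit.

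Each arc vertex, and each side of a polygon vertex, gives an object of $\F_1$, namely the image of $F_i$. It is well defined up to shift. It does not change when other arcs are removed, since the gluing equivalences are equivariant.

Let $(\widetilde\Sigma,\widetilde M)$ be the universal cover. The incidence graph of the lifted decomposition is a tree. We can map it to $G_\Gamma$, as a covering of a component, so that any given vertex is in the image. Pull back the diagram, and let $\widetilde\F\to\F_1$ be the resulting functor from its colimit. By the above, $\widetilde\F$ and this functor are unchanged along any chain of removals and insertions of arcs.

Each lift $\tilde a$ of an arc or boundary segment gives an object $o(\tilde a)\in\widetilde\F$, up to shift. Put $\ol K=[\widetilde\F]/(2,q-1,\pi-1)$. By \eqref{eq:flag} and \eqref{eq:s}, the classes of the sides of a lifted polygon add up to zero in $\ol K$. We get a homomorphism
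\begin{equation}\label{eq:H1}
H_1(\widetilde\Sigma,\widetilde M;\Z_2)\to\ol K,\qquad\tilde a\mapsto[o(\tilde a)],
\end{equation}
which is again unchanged by removals and insertions of arcs.

Now take $\Gamma=\Gamma_0$. By \eqref{eq:free}, the category at a polygon vertex has a semiorthogonal decomposition into the images of its sides other than $s_0$. The projection to one of these pieces kills the others. So the projections glue to functors on the colimits. For each lift $\tilde e$ of $e\in E$ we get $\gr_{\tilde e}\colon\widetilde\F\to K^b(\Proj\Bbbk[x])$. In the same way, each lift $\hat e$ of $e$ to $G_{\Gamma_0}$ gives a functor $\gr_{\hat e}$ on $\F_1$. Its pullback to $\widetilde\F$ is the sum of the $\gr_{\tilde e}$ with $\tilde e$ over $\hat e$. For $N\in\F_1$, put
\[
\ell_e(N)=\sum_{\hat e}\dim H^*\bigl(\Bbbk\otimes^{L}_{\Bbbk[x]}\gr_{\hat e}N\bigr).
\]

The lifts of the elements of $E$ form a tree, and they are a basis of $H_1(\widetilde\Sigma,\widetilde M;\Z_2)$. The functions $\dim H^*(\Bbbk\otimes^L\gr_{\tilde e}(-))\bmod2$ on $\ol K$ pull back under \eqref{eq:H1} to the dual basis.

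Let $N\in\F_1$ be an object attached to an arc $a$ of an arbitrary filling system. Choose $\widetilde\F$ so that $N$ is the image of some $o(\tilde a)$, and connect that system to $\Gamma_0$ by removals and insertions. Then $\gr_{\tilde e}o(\tilde a)\ne0$ for every $\tilde e$ on the geodesic of the tree which joins the endpoints of $\tilde a$. Therefore $\ell_e(N)$ is at least the number of occurrences of $e^{\pm1}$ in the reduced word for $a$.

Let $b\in\Gamma_0$, and let $N$ be an object attached to $b$. Then $\ell_e(N)=\delta_{e,b}$. By Theorem \ref{th:main}(b), $\phi(N)$ is attached to the arc $\phi(b)$, and by hypothesis $\ell_e(\phi(N))=\delta_{e,b}$. The reduced word for $\phi(b)$ is not empty, so it is $b^{\pm1}$. Thus $\phi$ preserves $\Gamma_0$. It induces an orientation preserving map of the single polygon which fixes the side $s_0$. Hence it preserves every side, and it is isotopic to the identity.
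\end{proof}

\end{document}
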